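\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{A Self-Affine Perimeter for the Edge-Isoperimetric Problem in the Biased Cube}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mu_p$ be the $p$-biased measure on the discrete cube. The edge boundary of a set $F$ is measured by its total influence
$$ I(F)=\sum_i\mu_p(\text{coordinate $i$ is pivotal for $F$}). $$
We show that, for every $p$ and every $\alpha$, the least value of $I(F)$ over all sets of measure $\alpha$ is the least perimeter of a monotone planar region of area $\alpha$, lengths being weighted by a self-affine deformation of the Takagi function. This is the sharp inequality for non-monotone sets which was left open by Ellis, Keller and Lifshitz. For $p$ close to $1/2$ we solve the planar problem: the minimum is attained by decision lists and obeys an explicit recursion. We show that this fails for small $p$. We also obtain the leading term in the Kleitman--West problem for dense sets in layers of linear rank.
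\end{abstract}

\section{Introduction}

\subsection{The biased cube and its isoperimetric profile}

The edge-isoperimetric problem for the uniform measure on the cube was solved by Harper, Lindsey, Bernstein and Hart \cite{Harper64,Lindsey,Bernstein,Hart}: initial segments of the lexicographic order have the smallest boundary among the sets of their size. Kalai asked for a version of this theorem for biased measures (see \cite{EKL19}).

Fix $0<p<1$ and put $q:=1-p$. We endow $\Omega:=\{0,1\}^{\mathbb N}$ with the product measure $\mu_p$ under which each coordinate equals $1$ with probability $p$, and we write $|F|:=\mu_p(F)$. Any other countably infinite set of coordinates will serve equally well. Subsets of $\{0,1\}^n$ are viewed as subsets of $\Omega$, and are called \emph{finite-dimensional}. If $F_{i,0}$ and $F_{i,1}$ are the two sections of a measurable set $F$ along coordinate $i$, we set
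$$ I_i(F):=|F_{i,0}\sd F_{i,1}|,\qquad I(F):=\sum_iI_i(F). $$
The problem is to find the \emph{isoperimetric profile}
$$ J_p(\alpha):=\inf\{I(F):\ |F|=\alpha\},\qquad 0\le\alpha\le1. $$
Clearly $J_p(\alpha)=J_p(1-\alpha)=J_q(\alpha)$. The classical bound (see \cite{KahnKalai,EKL19}) is
\begin{equation}\label{weak}
p\,I(F)\ \ge\ |F|\log_p|F|\qquad(p\le1/2).
\end{equation}
It is sharp when $|F|$ is a power of $p$. Ellis, Keller and Lifshitz \cite{EKL19} answered Kalai's question for increasing sets. They observed that their inequality is false for arbitrary sets whenever $p\ne1/2$, and left the general problem open. The standard reductions are not available for it: making a set monotone changes its measure, and the extremal sets are not nested.

\subsection{Lexicographic sets and self-affine functions}

Define $U:\Omega\to[0,1]$ by
$$ U(1x):=p\,U(x),\qquad U(0x):=p+q\,U(x). $$
The variable $U$ is uniformly distributed, and $L_s:=\{U<s\}$ is the increasing lexicographic set of measure $s$. Conditioning on the first coordinate, we see that $M_p(s):=I(L_s)$ satisfies
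\begin{equation}\label{selfaffine}
M_p(ps)=pM_p(s)+s,\qquad M_p(p+qs)=qM_p(s)+1-s .
\end{equation}
Thus $M_p$ is the continuous self-affine function that Janvresse, de la Rue and Velenik \cite{JRV} obtained from ergodic sums of the Pascal-adic transformation. We have $M_{1/2}=2T$, where $T$ is the Takagi function \cite{Takagi}, and Harper's theorem reads $J_{1/2}=2T$ (see \cite{Lev}). The theorem of \cite{EKL19}, which rests on the Kruskal--Katona theorem, states that for every $p\in(0,1)$
\begin{equation}\label{monotone}
I(F)\ \ge\ M_p(|F|)\qquad\text{for all finite-dimensional increasing $F$.}
\end{equation}

\subsection{The Kleitman--West problem}

The vertices of the Johnson graph are the points of $\{0,1\}^n$ with $k$ ones, two of them being adjacent when they differ in two coordinates. The Kleitman--West problem asks for the least number $b(n,k,m)$ of edges leaving a set of $m$ vertices. It was solved for $k=2$ in \cite{AK}, and Kleitman's conjectured answer was disproved for $k=3$ in \cite{AC99}. Further results for fixed $k$ are in \cite{Harper91,DGS}, and Zeng \cite{Zeng} recently gave asymptotics for every fixed $k$. Our results apply to the regime where $k$ is proportional to $n$.

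\section{Results}

We shall use an increasing and a decreasing lexicographic order together, on two independent blocks of coordinates. A \emph{region} is a set
$$ R=\{(s,t)\in[0,1]^2:\ s<\varphi(t)\}, $$
where $\varphi:[0,1]\to[0,1]$ is non-increasing. We denote by $|R|$ its area, and by $\psi(s)$ the height of its column above $s$. We give a vertical piece of boundary at abscissa $s$ the weight $M_p(s)$, and a horizontal piece at height $t$ the weight $M_p(1-t)$. The resulting perimeter is
$$ P_p(R):=\int_0^1M_p\bigl(\varphi(t)\bigr)\,dt+\int_0^1M_p\bigl(1-\psi(s)\bigr)\,ds . $$
To $R$ corresponds the set
$$ F_R:=\bigl\{(x,y)\in\Omega\times\Omega:\ \bigl(U(x),1-U(y)\bigr)\in R\bigr\}. $$

\begin{theorem}\label{main}
For every $p\in(0,1)$ and every $\alpha\in[0,1]$,
$$ J_p(\alpha)\ =\ \min\{P_p(R):\ R\text{ is a region of area }\alpha\}. $$
Moreover, if $R$ attains the minimum, then $|F_R|=\alpha$ and $I(F_R)=J_p(\alpha)$.
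\end{theorem}

The monotone inequality \eqref{monotone} corresponds to vertical strips. The formula is effective. Among the staircases drawn on an $N\times N$ grid, minimizing $P_p$ for a given area is a shortest path problem with $O(N^4)$ states. By Lemma~\ref{planar} below, its solution gives $J_p$ with an error $O_p(N^{-1}\ln N)$.

\subsection{Interpretation on the Johnson graph}

The same planar problem gives the leading term in the Kleitman--West problem.

\begin{theorem}\label{johnson}
If $n\to\infty$, $k/n\to p\in(0,1)$ and $m/\binom nk\to\alpha$, then
$$ \frac{b(n,k,m)}{n\binom nk}\ \longrightarrow\ pq\,\min\{P_p(R):\ |R|=\alpha\}. $$
\end{theorem}

\subsection{The profile for a bias close to one half}

Choose distinct coordinates $i_1,i_2,\dots$ and values $v_1,v_2,\ldots\in\{0,1\}$. The sets
$$ \Lambda_\xi:=\Bigl\{\omega\in\Omega:\ \sum_{r\ge1}2^{-r}\,\mathbf 1_{\{\omega_{i_r}\ne v_r\}}<\xi\Bigr\},\qquad0\le\xi\le1, $$
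are called \emph{decision lists}, and the family $(\Lambda_\xi)$ is called a \emph{chain}. To decide membership in a decision list, one reads the coordinates in turn, and at each step one of the two values settles the question. Conditioning on the first step shows that the least influence $B_p(\alpha)$ of a decision list of measure $\alpha$ satisfies
\begin{equation}\label{bellman}
B_p(\alpha)=\min\Bigl\{\frac\beta w+wB_p\Bigl(\frac\beta w\Bigr):\ w\in\{p,q\},\ \beta\in\{\alpha,1-\alpha\},\ \beta\le w\Bigr\}.
\end{equation}
The right-hand side is a contraction for the supremum norm, so \eqref{bellman} has only one bounded solution. Following the minimizing choices produces a list with influence $B_p(\alpha)$.

\begin{theorem}\label{near}
There exists $p_0<1/2$ such that $J_p=B_p$ for all $p\in[p_0,1-p_0]$. For these biases and for every $\alpha$, some decision list has the least influence among all sets of measure $\alpha$.
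\end{theorem}

The proof uses compactness and does not provide a numerical value for $p_0$.

\subsection{An example where decision lists are not optimal}

Some restriction on $p$ is needed in Theorem~\ref{near}.

\begin{theorem}\label{small}
Let $F:=\{x_1=1,\,y_1=0\}\cup\{x_2=1,\,y_2=0\}$. As $p\to0$,
$$ B_p(|F|)\ \ge\ I(F)+(2-o(1))\,p^3 . $$
In particular $J_p\ne B_p$ for all sufficiently small $p$.
\end{theorem}

\section{Proofs}

\subsection{The set associated with a planar region}

Put $\lambda:=\max(p,q)$. The following two inequalities are checked edge by edge:
\begin{gather}
I_i(A\cup B)+I_i(A\cap B)\le I_i(A)+I_i(B),\label{submod}\\
|I_i(A)-I_i(B)|\le|A\sd B|/(1-\lambda).\label{lip}
\end{gather}

\begin{lemma}\label{planar}
For every region $R$ we have $|F_R|=|R|$ and $I(F_R)=P_p(R)$. If $|R\sd R'|=\delta$, then $|P_p(R)-P_p(R')|=O_p(\delta\ln(2/\delta))$. The regions form a compact space for the distance $|R\sd R'|$, and $(p,R)\mapsto P_p(R)$ is continuous.
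\end{lemma}

\begin{proof}
For fixed $y$, the section of $F_R$ is $L_{\varphi(t)}$, where $t=1-U(y)$. For fixed $x$ it is, up to a null set, the complement of $L_{1-\psi(s)}$, where $s=U(x)$. Fubini's theorem gives the first assertion.

Outside a single cylinder, the first $i-1$ coordinates determine membership in $L_s$. Hence $x_i$ and $y_i$ have influence at most $\lambda^{i-1}$ on $F_R$. Summing over $i$ the smaller of this bound and \eqref{lip} gives the second assertion.

Compactness is Helly's selection theorem. Equations \eqref{selfaffine} exhibit the bounded function $M_p$ as the fixed point of a $\lambda$-contraction. This contraction preserves the continuous functions vanishing at $0$ and $1$, and its action on each of them depends continuously on $p$. So $(p,s)\mapsto M_p(s)$ is continuous. We conclude since $|R\sd R'|=\|\varphi-\varphi'\|_1=\|\psi-\psi'\|_1$.
\end{proof}

\begin{lemma}\label{finite}
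Let $g$ be continuous on $[0,1]$. If $I(F)\ge g(|F|)$ for all finite-dimensional $F$, then this holds for all measurable $F$.
\end{lemma}

\begin{proof}
Let $u_n$ be the conditional expectation of $\mathbf 1_F$ given the first $n$ coordinates. The integral $\int_0^1I_i(\{u_n>a\})\,da$ is the mean absolute increment of $u_n$ along coordinate $i$, which is at most $I_i(F)$. For $0<a<1$ we have $|\{u_n>a\}|\to|F|$. We sum over $i$ and apply Fatou's lemma.
\end{proof}

In particular, \eqref{weak} and Harper's theorem hold for all measurable sets.

\subsection{Proof of Theorem \ref{main}}

By Lemma~\ref{planar}, the minimum in the statement exists and is at least $J_p(\alpha)$. It is continuous in $\alpha$, because a region can be enlarged or shrunk to any prescribed area. By Lemma~\ref{finite}, it remains to find, for each finite-dimensional $F$, a region $R$ with $|R|=|F|$ and $P_p(R)\le I(F)$.

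We first split every coordinate into an increasing and a decreasing copy. Let $F_0,F_1$ be the sections of $F$ along coordinate $i$. We replace this coordinate by two coordinates $x_i,y_i$, and define $F'$ through its four sections:
$$
\begin{array}{c|cccc}
(x_i,y_i)&(1,1)&(0,0)&(1,0)&(0,1)\\ \hline
\text{probability}&p^2&q^2&pq&pq\\
\text{section of }F'&F_1&F_0&F_0\cup F_1&F_0\cap F_1
\end{array}
$$
The set $F'$ is increasing in $x_i$ and decreasing in $y_i$. It keeps any monotonicity that $F$ had in the other coordinates. Its measure is
$$ (p^2+pq)|F_1|+(q^2+pq)|F_0|=|F|. $$
The influences of $x_i$ and $y_i$ are $|F_1\setminus F_0|$ and $|F_0\setminus F_1|$, which add up to $I_i(F)$. For any other coordinate $j$, \eqref{submod} gives
$$ I_j(F')\le(p^2+pq)I_j(F_1)+(q^2+pq)I_j(F_0)=I_j(F). $$
After treating each original coordinate in this way, we may assume that $F\subset\{0,1\}^n\times\{0,1\}^n$ is increasing in $x$ and decreasing in $y$.

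We now compress one block at a time, as is customary for products \cite{AC97}. Let $f(y)$ be the measure of the section of $F$ at $y$. By \eqref{monotone}, the influences of the $x_i$ add up to at least $\mathbb E\,M_p(f(y))$. Since the sections decrease with $y$, the influence of $y_j$ is the mean absolute increment of $f$ along $y_j$, that is, $\int_0^1I_j(\{f>s\})\,ds$. Let $\psi(s):=|\{f>s\}|$. The complement of $\{f>s\}$ is increasing, so a second use of \eqref{monotone} yields
$$ I(F)\ \ge\ \mathbb E\,M_p\bigl(f(y)\bigr)+\int_0^1M_p\bigl(1-\psi(s)\bigr)\,ds. $$
Let $R$ be the region defined by the non-increasing rearrangement $\varphi$ of $f$. Its columns have heights $\psi(s)$, its area is $\mathbb Ef=|F|$, and the right-hand side above is $P_p(R)$.
\qed

\subsection{Proof of Theorem \ref{johnson}}

We must show that the limit is $pqJ_p(\alpha)$. Put $V:=\binom nk$. In a uniformly chosen vertex, any fixed number of coordinates have a law tending to $\mu_p$. Therefore a fixed finite-dimensional set $D$ defines a set of $(|D|+o(1))V$ vertices. The number of its boundary edges which exchange a given coordinate $i$ with a coordinate not involved in $D$ is $(pqI_i(D)+o(1))nV$. Only $O(V)$ edges exchange two coordinates involved in $D$.

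\emph{Upper bound.} Let $R$ be a minimizing region. Let $D_N$ be the union of the cylinders on $x_1,\dots,x_N,y_1,\dots,y_N$ which are contained in $F_R$ up to a null set. It corresponds to a region, and $|F_R\setminus D_N|\le2\lambda^N$. Hence $I(D_N)\to J_p(\alpha)$ by Lemma~\ref{planar}.

We place $D_N$ on the first $2N$ coordinates of the Johnson graph. To reach the size $m$, we add or remove a set $Z$ of at most $(2\lambda^N+o(1))V$ vertices, taking the first available ones in lexicographic order. At most $2Nn\,\#Z$ boundary edges of $Z$ change one of the first $2N$ coordinates. Consider any other boundary edge of $Z$, and let $i>2N$ be the first coordinate that it changes. Both its ends agree with the last vertex of $Z$ on the first $i-1$ coordinates.

Fix $\lambda_1\in(\lambda,1)$. By the local limit theorem for the binomial law, the proportion of vertices with prescribed first $i$ coordinates is $O(\lambda_1^{\min(i,n/2)})$. So $Z$ has $O(N\lambda_1^N+o(1))\,nV$ boundary edges. We let $n\to\infty$, and then $N\to\infty$.

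\emph{Lower bound.} We use the junta theorem of Wimmer \cite{Wimmer} (see also \cite{Filmus}): if $k/n$ stays away from $0$ and $1$, a set with at most $KnV$ boundary edges differs in at most $\varepsilon V$ vertices from a set determined by $N(K,\varepsilon)$ coordinates.

By the upper bound, this applies to optimal sets $A_n$. We use it with $\varepsilon=1/r$ for $r=1,2,\dots$, and number the coordinates so obtained in their order of appearance. From any subsequence, a diagonal extraction gives fixed finite-dimensional sets $D_r$ such that $A_n$ differs from $D_r$ in at most $V/r$ vertices for large $n$. Since $|D_r\sd D_{r'}|\le1/r+1/r'$, the $D_r$ converge in measure to a set $F$, and $|F|=\alpha$.

Fix $N$. Each vertex lies on at most $Nn$ edges changing one of the first $N$ coordinates. Along the extracted subsequence, we thus have
$$ \liminf\frac{b(n,k,m)}{nV}\ \ge\ pq\sum_{i\le N}I_i(D_r)-\frac Nr . $$
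We let $r\to\infty$, using \eqref{lip}, and then $N\to\infty$. The right-hand side tends to $pqI(F)\ge pqJ_p(\alpha)$.
\qed

\subsection{Proof of Theorem \ref{near}}

We may assume that $p\le1/2$. In this subsection, $o(1)$ denotes a quantity tending to $0$ as $p\to1/2$, uniformly in all the sets involved. We call $F$ \emph{optimal} if $I(F)=J_p(|F|)$. We shall prove the following statement.

\begin{quote}
$(*)$ If $p$ is close to $1/2$, every optimal set $F_R$ with $0<|F_R|\le1/2$ has a section of measure $0$ or $1$ along some coordinate.
\end{quote}

This is sufficient. If one section of $F$ is null, and the other one, $G$, corresponds to a value of probability $w$, then $|F|=w|G|$ and $I(F)=|G|+wI(G)$. If a section is full, the same applies to the complement. So $J_p(\alpha)$ is at most each term of the minimum in \eqref{bellman} written for $J_p$, and by $(*)$ it equals one of them for $0<\alpha\le1/2$. By symmetry $J_p$ solves \eqref{bellman}, and it is bounded, whence $J_p=B_p$.

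\paragraph{The excess.} Logarithms are now in base $1/p$. We set
$$ \ell(a):=a\log(1/a),\qquad h(a,b):=\ell(a)+\ell(b)-\ell(a+b), $$
$$ E(F):=pI(F),\qquad X(F):=E(F)-\ell(|F|),\qquad X^*(a):=pJ_p(a)-\ell(a). $$
The function $h$ is homogeneous of degree one and increasing in each variable. By \eqref{weak}, $X\ge0$. With $\theta:=0.42$, Appendix~\ref{app} shows that for $p$ close to $1/2$
\begin{equation}\label{theta}
X^*(a)\le X(L_a)\le\theta a\qquad(0\le a\le1).
\end{equation}
A \emph{subcube} $C$ is defined by finitely many constraints $\omega_i=v_i$. The quantity $e(C):=X(C)/|C|$ equals the number of constraints with $v_i=0$, multiplied by $p/q-\log(1/q)$. This factor is non-negative and $o(1)$. If $G$ depends only on the free coordinates of $C$, then
\begin{equation}\label{product}
E(C\cap G)=|G|E(C)+|C|E(G),\qquad X(C\cap G)=|C|\bigl(|G|e(C)+X(G)\bigr).
\end{equation}
The $r$th coordinate of a chain matters with probability at most $q^{r-1}$. Hence, uniformly over all chains, $|\Lambda_\xi|=\xi+o(1)$ and $E(\Lambda_\xi)=T(\xi)+o(1)$.

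\paragraph{Removing and adding mass.} Let $A$ and $S$ be disjoint. Suppose that each point of $S$ has at most one neighbour in $A$, and let $S_1$ be the set of those which have one. The weight of an edge is at most $1/p$ times the weight of either end, so
\begin{equation}\label{remove}
E(A\cup S)\ \ge\ E(A)+E(S)-2|S_1|\ \ge\ E(A)+\ell(|S|)-2|S_1|.
\end{equation}
Next let $A\subset B$, $\Delta:=|B\setminus A|>0$, and let $G$ depend on coordinates not used by $A$ and $B$. Then
\begin{equation}\label{mix}
E\bigl(A\cup(B\cap G)\bigr)=(1-|G|)E(A)+|G|E(B)+\Delta E(G).
\end{equation}
Taking for $G$ a copy of $L_{\delta/\Delta}$ on new coordinates, we get for $0\le\delta\le\Delta$
\begin{equation}\label{add}
pJ_p(|A|+\delta)\le E(A)+\ell(\delta)+\delta\bigl(\pi(A,B)+\theta\bigr),
\quad\text{where}\quad \pi(A,B):=\frac{E(B)-E(A)-\ell(\Delta)}{\Delta}.
\end{equation}
Note that $\pi(A,\Omega)\le0$.

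\begin{lemma}\label{place}
Let $F$ be optimal and $A\subset F$. Let $K$ be a set with $d:=|K|-|F|>0$, and put $z:=|F\setminus(A\cap K)|$. Then $|K\setminus A|=d+z$, and
$$ (d+z)\,\pi(A,A\cup K)\ \le\ X(K)-X(F)-h(|F|,d)+h(d,z)+\theta z. $$
\end{lemma}

\begin{proof}
We have $|A\cap K|=|F|-z$. By \eqref{submod}, $E(A\cup K)-E(A)\le E(K)-E(A\cap K)$. By \eqref{add} for the pair $(A\cap K,\Omega)$, $E(F)\le E(A\cap K)+\ell(z)+\theta z$. Combining these inequalities gives the result.
\end{proof}

We also need an approximate description of the optimal sets, whose proof is postponed.

\begin{proposition}\label{structure}
Let $F=F_R$ be optimal, with $0<|F|\le1/2$. There exist a subcube $C$, a chain on its free coordinates, and $\xi\in[1/2,1]$, such that
\begin{gather}
|F\sd(C\cap\Lambda_\xi)|=o(1)\,|C|,\label{close}\\
X(F)\ge|C|\bigl(\xi e(C)+T(\xi)-\ell(\xi)-o(1)\bigr).\label{lower}
\end{gather}
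In particular $e(C)\le\theta+o(1)$, by \eqref{theta}.
\end{proposition}

\paragraph{A bound on the increments of $X^*$.} Let $F=F_R$ be optimal with $|F|=a\le1/4$. Then $C\ne\Omega$ in Proposition~\ref{structure}. Drop one constraint of $C$ to get $C^+$, and let $K:=C^+\cap\Lambda_\xi$. Then $|K|=(2+o(1))a$. By \eqref{product} and \eqref{lower}, $X(K)\le2X(F)+o(1)a$. Lemma~\ref{place} with $A=F$ gives $\pi(F,F\cup K)\le\theta-2+o(1)$. So, by \eqref{add},
\begin{equation}\label{increment}
X^*(a+b)\le X^*(a)+h(a,b)-1.15\,b\qquad(0<a\le1/4,\ 0\le b\le a/2).
\end{equation}

We now take $F$ as in $(*)$, with $C$ and $\xi$ given by Proposition~\ref{structure}.

\paragraph{Sets far from a subcube.} Suppose that $\xi=1/2+u$ with $0.09\le u\le0.31$. As $|F|\le1/2$, the subcube $C$ has at least one constraint. Let $S$ be the part of $F$ violating it. Put $A:=F\setminus S$ and $\delta:=|S|=o(1)|C|$.

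Let $u':=1/4$ if $u\le1/6$, and $u':=1/2$ otherwise. Then $c:=u'-u$ lies in $[1/12,2u]$. From \eqref{selfaffine} we have $T(1/2+u)=1/2-2u+T(u)$. Moreover $T(u)\ge u\log_2(1/u)$, with equality at $u'$. Hence
$$ T(\xi+c)-T(\xi)-\ell(c)\ \le\ -2c-h(u,c)+o(1)\ \le\ -3.37\,c, $$
because $h(1/2,1)\to1.377\ldots$ We apply Lemma~\ref{place} with $K:=C\cap\Lambda_{\xi+c}$. Here $d=(c+o(1))|C|$ and $z=o(1)|C|$. Using \eqref{product} and \eqref{lower}, we find
$$ \pi(A,A\cup K)\le e(C)-3.37+o(1). $$
So \eqref{add} gives $E(F)\le E(A)+\ell(\delta)-2.5\,\delta$, whereas \eqref{remove} gives $E(F)\ge E(A)+\ell(\delta)-2\delta$. Thus $\delta=0$, and $(*)$ holds.

\paragraph{Sets close to a subcube.} In the remaining cases, $\xi>0.81$ or $\xi<0.59$. In the second one we replace $C$ by the subcube $C\cap\Lambda_{1/2}$. We then have
$$ |F\sd C|\le|C|/5,\qquad e(C)\le\theta+o(1),\qquad C\ne\Omega. $$
Let $S:=F\setminus C$ and $H:=C\setminus F$. We first show that one of them is null. Otherwise, define
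$$ a_S:=\frac{E(C\cup S)-E(C)}{|S|},\qquad a_H:=\frac{E(C\setminus H)-E(C)}{|H|}. $$
By \eqref{submod}, $E(F)\ge E(C)+|S|a_S+|H|a_H$. By \eqref{remove}, $a_S\ge\log(1/|S|)-2$. By \eqref{product} and \eqref{weak}, $a_H\ge\log(|C|/|H|)-\log(1/|C|)-e(C)$.

Let $m\le m'$ be the two numbers $|S|,|H|$. We apply \eqref{mix} to the pair $(C,C\cup S)$ and the complement of $L_{m/m'}$ if $|S|\ge|H|$, and to $(C\setminus H,C)$ and $L_{m/m'}$ otherwise. This produces a set $F'$ with $|F'|=|F|$ and
$$ E(F)-E(F')\ \ge\ m\Bigl(a_S+a_H-\log\frac{m'}m-\theta\Bigr)\ \ge\ m\Bigl(2\log\frac{|C|}{m'}-2-e(C)-\theta\Bigr)\ >\ 0, $$
a contradiction. If $S$ is null, $(*)$ holds. We may therefore assume that $F=C\cup S$ with $|S|>0$.

Let $C_j$ be the subcube obtained by reversing the $j$th constraint of $C$. Since $C\cup C_j$ is a subcube with $e(C\cup C_j)\le e(C)$, we have
$$ \pi_j:=\pi(C,C\cup C_j)\le e(C)-2+o(1)\le-1.57. $$
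By \eqref{mix}, the least value of $E(C\cup S)$ over the sets $S\subset C_j$ of measure $s\le|C|/5$ is
$$ E(C)+\ell(s)+s\pi_j+|C_j|\,X^*(s/|C_j|). $$
Let $W(s)$ be the minimum of these values over $j$. As $s/|C_j|\le1/4$, \eqref{theta} and \eqref{increment} yield
\begin{align}
W(s)&\le E(C)+\ell(s)-1.15\,s,\label{W1}\\
W(s)&\le W(s-\delta)+\ell(\delta)-2.7\,\delta\qquad(0\le\delta\le s/3).\label{W2}
\end{align}

Consider any $S$ disjoint from $C$, with $0<s:=|S|\le|C|/5$. Let $r$ be the number of constraints violated by a non-null part of $S$. We claim that $E(C\cup S)\ge W(s)$, with strict inequality if $r\ge2$. This is clear for $r=1$. For $r\ge2$ we argue by induction, distinguishing three cases.
\begin{itemize}
\item Some constraint is violated by a part of $S$ of measure $\delta\in(0,0.28s]$. Removing this part and using \eqref{remove} and the induction hypothesis, we get $E(C\cup S)\ge W(s-\delta)+\ell(\delta)-2\delta$. This exceeds $W(s)$ by \eqref{W2}.
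\item Some constraint is violated by a part of measure $\delta\in(0.28s,0.72s]$. Two uses of \eqref{remove} give $E(C\cup S)\ge E(C)+\ell(s)+h(\delta,s-\delta)-2s$. This exceeds $W(s)$ by \eqref{W1}, since $h(0.28,0.72)\to0.855\ldots$
\item Two constraints are each violated by a part of measure greater than $0.72s$. Points violating both have no neighbour in $C$, so \eqref{remove} gives $E(C\cup S)\ge E(C)+\ell(s)-1.12s$. This again exceeds $W(s)$.
\end{itemize}
The claim follows. For the optimal set $F$ we have $E(F)\le W(s)$, so $r=1$. If $C$ has at least two constraints, one of them is not violated, and $F$ has a null section. If $C$ has only one, then $F\supset C$ has a full section. This proves $(*)$.
\qed

\begin{proof}[Proof of Proposition~\ref{structure}]
The measure of $F$ may be arbitrarily small, so we rescale and use a concentration-compactness argument in the manner of Lions \cite{Lions}. Take $p_n\to1/2$ and optimal sets $F_n=F_{R_n}$ of measure $\alpha_n\in(0,1/2]$. It is enough to show that, for each $\varepsilon>0$, the conclusions hold along a subsequence with $\varepsilon$ in place of $o(1)$. We extract subsequences freely, and often drop the index $n$.

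\emph{Most of the mass lives at a single scale.} Let $(s,t)$ be a uniform point of $R$, and let $\mathcal I$ be the mutual information of $s$ and $t$. Their densities are $\psi/\alpha$ and $\varphi/\alpha$. Applying \eqref{weak} to the rows and the columns, we obtain
$$ \theta\alpha\ \ge\ X(F)\ \ge\ \int_0^1\ell(\varphi(t))\,dt+\int_0^1\ell(\psi(s))\,ds-\ell(\alpha)\ =\ \alpha\,\mathcal I. $$
Let $\sigma$ be the median of $s$. The map $(s,t)\mapsto(s/\sigma,t\sigma/\alpha)$ sends $R_n$ to a set $\tilde R_n$ of area $1$, with boundary functions $\tilde\varphi_n,\tilde\psi_n$. By Helly's theorem, $\tilde R_n$ converges locally in measure to a set $\tilde R$. For integers $N$, put
$$ \rho_N:=\limsup_n\,N\max\bigl(\tilde\varphi_n(N),\tilde\psi_n(N)\bigr). $$
Since $N\tilde\psi_n(N)\le2|\tilde R_n\cap\{N/2<s<N\}|$, and similarly for $\tilde\varphi_n$, we have $\rho_N\to0$.

Let $m_1:=\lim_N\lim_n|\tilde R_n\cap\{s>N\}|$, and define $m_2$ in the same way with $t$. Then $|\tilde R|=1-m_1-m_2$. Both $m_1$ and $m_2$ are at most $1/2$, since the median of $s$ is now $1$, and $t>N$ forces $s\le1/N$. Inside $\tilde R_n$, the events $\{s>N\}$ and $\{t<\tilde\psi_n(N)\}$ differ by an area at most $N\tilde\psi_n(N)$. The mutual information of their indicators is at most $\mathcal I$. In the limit, the binary entropy of $m_1$ is thus at most $\theta$, so $m_1<0.1$. Likewise $m_2<0.1$, and $|\tilde R|>0.8$.

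\emph{Localization.} Fix a large $N$. Below, $\varepsilon_N$ denotes positive quantities which tend to $0$ as $N\to\infty$. Let $i,j\ge0$ be the largest integers such that $p^i\ge\min(1,N\sigma)$ and $q^j\ge\min(1,N\alpha/\sigma)$. The rectangle $[0,p^i]\times[0,q^j]$ corresponds to the subcube
$$ Q:=\{x_1=\dots=x_i=1,\ y_1=\dots=y_j=0\}. $$
Since $\alpha/2\le\sigma\le1$, we have $\alpha\le|Q|\le9N^2\alpha$. Write $F\cap Q=Q\cap G$, where $G$ depends on the free coordinates. The set $G$ corresponds to a region $R'_n$. Put $\beta:=|G|$ and $b:=|F\setminus Q|/|Q|$. For $N$ and $n$ large, $\beta\ge0.79(\beta+b)$.

The points of $F$ which violate only the constraint $x_r=1$ have total measure at most
$$ p^{i-1}q\,\psi(p^r)\ \le\ 2\min\bigl(p^i\psi(p^i),\,p^{i-r}\alpha\bigr). $$
If $i\ge1$, then $p^i\psi(p^i)\le3N\tilde\psi_n(N)\alpha$. The same bounds hold for the constraints on $y$, with $\varphi$ and $q$ in place of $\psi$ and $p$. Summing, we see that the points of $F\setminus Q$ with a neighbour in $Q$ have measure at most $\varepsilon_N\alpha$ for large $n$. By \eqref{remove} and \eqref{product},
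\begin{equation}\label{local}
X(F)\ \ge\ |Q|\bigl(\beta e(Q)+X(G)+h(\beta,b)-\varepsilon_N\beta\bigr).
\end{equation}
Together with \eqref{theta}, this gives $e(Q)\le0.6$. Now compare $F$ with the set $Q\cap L_{\beta+b}$, which has the same measure. By optimality, \eqref{product} and \eqref{local},
$$ E(G)+\ell(b)\ \le\ pM_p(\beta+b)+0.6\,b+\varepsilon_N\beta . $$

\emph{Passage to the limit.} Let $n\to\infty$ with $N$ fixed. We may assume that $R_n'\to R'$ and that $\beta$ and $b$ converge. We keep the same letters for their limits, and note that $\beta>0$. Harper's theorem, applied to the set whose sections along one coordinate are $L_\beta$ and $L_b$, gives $T(\beta+b)\le T(\beta)+T(b)-2b$. Also $T(b)\le b\log_2(1/b)+\theta b$. By Lemma~\ref{planar} we conclude that
$$ \Bigl(\tfrac12P_{1/2}(R')-T(\beta)\Bigr)+0.98\,b\ \le\ \varepsilon_N\beta . $$
Both terms on the left are non-negative, so both are at most $\varepsilon_N\beta$.

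We approximate $R'$ by a region made of dyadic squares. At $p=1/2$, this region defines a finite-dimensional set $D$, of measure $\beta'$ say. For other values of $p$, the same set $D$ corresponds to a staircase depending continuously on $p$. With a fine enough approximation, we therefore have
$$ |\beta'-\beta|\le\varepsilon_N\beta,\qquad I(D)-2T(\beta')\le\varepsilon_N\beta\ \text{ at }p=1/2,\qquad\limsup_n\mu_{p_n}(G\sd D)\le\varepsilon_N\beta. $$
The stability theorem of Ellis, Keller and Lifshitz \cite{EKL18} states that, for the uniform measure, every finite-dimensional $D$ of measure $\beta'$ satisfies $|D\sd\Lambda_{\beta'}|\le C_0\,(I(D)-2T(\beta'))$ for some chain, where $C_0$ is an absolute constant. Both sets are finite-dimensional, so $\mu_{p_n}(G\sd\Lambda_{\beta'})\le\varepsilon_N\beta$ for large $n$.

Choose $r$ such that $\xi:=2^r\beta'\in(1/2,1]$. Let $C:=Q\cap\Lambda_{2^{-r}}$, and take the chain formed by the remaining coordinates. Since $b\le\varepsilon_N\beta$, \eqref{close} holds with error $\varepsilon_N$. Next, $e(C)-e(Q)\to0$ because $r$ is fixed, and $\liminf X(G)\ge T(\beta)-\beta\log_2(1/\beta)$. The function $T(a)/a-\log_2(1/a)$ is continuous and invariant under $a\mapsto a/2$, so its values at $\beta$ and at $\xi$ differ by at most $\varepsilon_N$. Thus \eqref{local} gives \eqref{lower} with error $\varepsilon_N$. It remains to choose $N$ large.
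\end{proof}

\subsection{Proof of Theorem \ref{small}}

Here all asymptotic notation refers to $p\to0$. Put $v(a):=a(1-a)$ and $\Sigma(a):=B_p(a)-v(a)/(pq)$. Equation \eqref{bellman} becomes
$$ \Sigma(a)=\min\bigl\{v(\beta/w)+w\,\Sigma(\beta/w)\bigr\}, $$
with the same choices of $w$ and $\beta$. By iteration, $\Sigma\ge0$. Since $\Sigma(a)=\Sigma(1-a)$, the available moves from a point $a\le1/2$ are
\begin{center}
(A) $a\mapsto(a-p)/q$ if $a\ge p$,\qquad(B) $a\mapsto a/q$,\qquad(C) $a\mapsto a/p$ if $a\le p$.
\end{center}
A move to $a'$ costs $v(a')$, and later costs are then multiplied by $q$, $q$ or $p$ respectively.

The set $F$ has measure $a_0:=1-(1-pq)^2$ and influence $2(1-pq)$, so
$$ I(F)-\frac{v(a_0)}{pq}=pq(1-pq)(3-pq)=3p-7p^2+9p^3+O(p^4). $$
We must therefore show that $\Sigma(a_0)\ge3p-7p^2+11p^3+o(p^3)$.

The moves B and C commute, with the same total cost. So we only need to consider sequences which begin with C, or with some number $j\ge0$ of moves B followed by a move other than B or C. In the latter case, $a/q^j\ge p$. Starting from $a$, each successive move B contributes $(1+o(1))a$ as long as the current point is $O(p)$. This has two consequences.

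First, let $a=O(p^2)$. Reaching $p$ by moves B takes at least a constant times $p^{-1}\ln(1/p)$ steps, and costs much more than $a/p$. Beginning with C costs at least $v(a/p)$. Hence $\Sigma(a)\ge(1-o(1))a/p$.

Second, let $a=p+\kappa p^2$ with $\kappa>0$ bounded. For fixed $j$, a sequence beginning with $\mathrm B^j\mathrm A$ costs at least $(\kappa+2j-o(1))p$, and long runs of B cost more than any given multiple of $p$.

We now follow the moves A, C, A, A, C from $a_0$, replacing the point by its complement after the first C. The table gives the successive points. The lower bounds are obtained from the bottom row upwards.
$$
\begin{array}{l|c|l}
\text{point}&\text{move}&\text{lower bound for }\Sigma\\ \hline
a_0=2p-3p^2+2p^3-p^4&\mathrm A&3p-7p^2+11p^3+o(p^3)\\
a_1=p-2p^2-p^4/q&\mathrm C&2p-2p^2+5p^3+o(p^3)\\
a_2=2p+p^3/q&\mathrm A&2p+4p^2+o(p^2)\\
a_3=p+p^2+2p^3+O(p^4)&\mathrm A&p+5p^2+o(p^2)\\
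a_4=p^2+3p^3+O(p^4)&\mathrm C&p+5p^2+o(p^2)\\
a_5=p+3p^2+O(p^3)&&3p+o(p)
\end{array}
$$
It remains to check that the other beginnings cost more. For $a_5$, $a_4$ and $a_3$ this follows from the two consequences above. From $a_2$, the beginnings BA and BB both cost at least $(3-o(1))p$. From $a_1<pq^2$, at least three moves B are needed to reach $p$, which costs at least $(3-o(1))p$. From $a_0$, the beginning BB costs $(4-o(1))p$. Finally, the beginning BA leads from $a_0$ to $2p-p^2+p^3$ and then to $p+p^3/q$. We have $\Sigma(p+p^3/q)\ge(1-o(1))p^2$, since from that point B costs $(1+o(1))p$ and A leads to $p^3/q^2$. So this sequence costs at least
$$ (2p-5p^2)+(p-2p^2)+p^2+o(p^2)=3p-6p^2+o(p^2), $$
which exceeds the bound in the first row.
\qed

\section{Open problems}

\subsection{The transition between the two regimes}

Theorem~\ref{main} holds for every bias, but we have reduced the planar problem to a one-variable recursion only near $1/2$. Is the set of $p$ for which $J_p=B_p$ an interval, and what are its endpoints?

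\subsection{Shape of the minimizing regions}

A decision list corresponds to a staircase whose corners accumulate at no more than one point. For small $p$, can a minimizing region always be chosen as a staircase whose corners have finitely many accumulation points?

\subsection{Johnson graphs}

Theorem~\ref{johnson} gives only the leading term of $b(n,k,m)$. When $k/n$ is close to $1/2$ and the density is bounded away from $0$ and $1$, does the exact statement $(*)$ hold for optimal sets in the Johnson graph?

\appendix
\section{An upper bound for the excess of lexicographic sets}\label{app}

We prove \eqref{theta}. By \eqref{selfaffine}, the ratio $X(L_a)/a$ is invariant under $a\mapsto pa$, so it is enough to consider $a\in[p,1]$. By the joint continuity of $M_p(a)$, and since $\log_2(4/3)<0.42$, it suffices to show that
$$ T(a)\ \le\ u(a):=a\log_2\frac4{3a}\qquad(0\le a\le1). $$
This is equivalent to a classical bound on sums of binary digits (see \cite{McIlroy}), and we include a short proof.

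Applying \eqref{selfaffine} twice gives $\sup T\le\frac12+\frac14\sup T$, so $T\le2/3$. The function $u$ is concave and equals $2/3$ at $1/3$ and at $2/3$. Hence $T\le u$ on $[1/3,2/3]$. On $[0,1/3]$ we have $(T-u)(a)=\frac12(T-u)(2a)$. On $[2/3,1]$, the function $u(a)-u(1-a)$ is convex, vanishes at $2/3$, and has derivative $3-2/\ln2>0$ there. So $(T-u)(a)\le(T-u)(1-a)$ on this interval. Altogether $\sup(T-u)\le\max\bigl(0,\frac12\sup(T-u)\bigr)$, which gives $T\le u$.

\begin{thebibliography}{99}

\bibitem{AC97} R. Ahlswede and N. Cai, \emph{General edge-isoperimetric inequalities, Part II: a local-global principle for lexicographical solutions}, European J. Combin. \textbf{18} (1997), 479--489.

\bibitem{AC99} R. Ahlswede and N. Cai, \emph{A counterexample to Kleitman's conjecture concerning an edge-isoperimetric problem}, Combin. Probab. Comput. \textbf{8} (1999), 301--305.

\bibitem{AK} R. Ahlswede and G. O. H. Katona, \emph{Graphs with maximal number of adjacent pairs of edges}, Acta Math. Acad. Sci. Hungar. \textbf{32} (1978), 97--120.

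\bibitem{Bernstein} A. J. Bernstein, \emph{Maximally connected arrays on the $n$-cube}, SIAM J. Appl. Math. \textbf{15} (1967), 1485--1489.

\bibitem{DGS} S. Das, W. Gan and B. Sudakov, \emph{The minimum number of disjoint pairs in set systems and related problems}, Combinatorica \textbf{36} (2016), 623--660.

\bibitem{EKL18} D. Ellis, N. Keller and N. Lifshitz, \emph{On the structure of subsets of the discrete cube with small edge boundary}, Discrete Analysis 2018:9.

\bibitem{EKL19} D. Ellis, N. Keller and N. Lifshitz, \emph{On a biased edge isoperimetric inequality for the discrete cube}, J. Combin. Theory Ser. A \textbf{163} (2019), 118--162.

\bibitem{Filmus} Y. Filmus, \emph{An orthogonal basis for functions over a slice of the Boolean hypercube}, Electron. J. Combin. \textbf{23} (2016), P1.23.

\bibitem{Harper64} L. H. Harper, \emph{Optimal assignments of numbers to vertices}, J. Soc. Indust. Appl. Math. \textbf{12} (1964), 131--135.

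\bibitem{Harper91} L. H. Harper, \emph{On a problem of Kleitman and West}, Discrete Math. \textbf{93} (1991), 169--182.

\bibitem{Hart} S. Hart, \emph{A note on the edges of the $n$-cube}, Discrete Math. \textbf{14} (1976), 157--163.

\bibitem{JRV} \'E. Janvresse, T. de la Rue and Y. Velenik, \emph{Self-similar corrections to the ergodic theorem for the Pascal-adic transformation}, Stoch. Dyn. \textbf{5} (2005), 1--25.

\bibitem{KahnKalai} J. Kahn and G. Kalai, \emph{Thresholds and expectation thresholds}, Combin. Probab. Comput. \textbf{16} (2007), 495--502.

\bibitem{Lev} V. F. Lev, \emph{Edge-isoperimetric problem for Cayley graphs and generalized Takagi functions}, SIAM J. Discrete Math. \textbf{29} (2015), 2389--2411.

\bibitem{Lindsey} J. H. Lindsey, \emph{Assignment of numbers to vertices}, Amer. Math. Monthly \textbf{71} (1964), 508--516.

\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, I}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984), 109--145.

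\bibitem{McIlroy} M. D. McIlroy, \emph{The number of 1's in binary integers: bounds and extremal properties}, SIAM J. Comput. \textbf{3} (1974), 255--261.

\bibitem{Takagi} T. Takagi, \emph{A simple example of the continuous function without derivative}, Proc. Phys.-Math. Soc. Japan \textbf{1} (1903), 176--177.

\bibitem{Wimmer} K. Wimmer, \emph{Low influence functions over slices of the Boolean hypercube depend on few coordinates}, Proc. 29th IEEE Conference on Computational Complexity (2014), 120--131.

\bibitem{Zeng} J. Zeng, \emph{Uniform asymptotics for the Kleitman--West problem}, arXiv:2611.05162 (2026).

\end{thebibliography}

\end{document}
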